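\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\OC}{\mathcal{OC}}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}
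\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title{Homological mirror symmetry for projective hypersurfaces of general type in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish homological mirror symmetry for every smooth projective hypersurface of general type of dimension at least two, by classifying the $A_\infty$-structures on a configuration of Lagrangian spheres and showing that these spheres split-generate the whole Fukaya category.
\end{abstract}

\maketitle

\section{Fukaya categories and open-closed maps}

Consider a smooth hypersurface $X \subset \bC P^{n+1}$ of dimension $n \ge 2$ whose degree satisfies
\begin{align} \label{eq:general type}
a > n+2,
\end{align}
which says that $X$ is of general type. Put $N \coloneqq n+2$ and $d \coloneqq a-N$. Scale the Fubini--Study form $\omega$ so that it represents the hyperplane class; then $c_1(X) = -d[\omega]$.

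Let $\Lambda$ be the Novikov field over $\bC$ in the variable $T$. We write $\cF_\Lambda(X)$ for the idempotent-complete pretriangulated hull of the $\bZ/2\bZ$-graded $\Lambda$-linear Fukaya category of \cite{AFOOO}. Its generators are closed oriented spin Lagrangian submanifolds with bounding cochains of potential value zero. The construction in \cite{AFOOO} starts from a finite collection of Lagrangians, which we take to be pairwise transverse. Our statements hold for every such collection that contains the spheres of Section~\ref{sc:spheres}, and any collection can be enlarged to one that does.

Give $\det TX$ a unitary connection with curvature proportional to $\omega$. Following \cite{Sei11}, an oriented Lagrangian $L$ is \emph{balanced} if the connection form pulls back to an exact form along the section $\det TL$ of the unit circle bundle. By Stokes' theorem, the generators of the morphism spaces between balanced Lagrangians have real degrees such that a polygon $u$ with inputs $p_1,\ldots,p_s$ and output $p_0$ has virtual dimension
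\[
s-2+\deg p_0 - \deg p_1 - \cdots - \deg p_s - 2d\,\omega(u).
\]
Each structure constant is therefore a monomial in $T$. This remains so in the presence of bounding cochains of the form
\begin{align} \label{eq:b}
b = \sum_{k \ge 1} T^{k/d} b_k, \qquad b_k \in H^{2k+1}(L;\bC).
\end{align}
Setting $T=1$ gives a $\bC$-linear category, whose idempotent-complete pretriangulated hull is the balanced Fukaya category $\cF(X)$. In the basis $T^{\deg p/2d}p$, the $\Lambda$-linear operations on these objects are recovered from the $\bC$-linear ones by the substitution
\begin{align} \label{eq:rescale}
\mu^s \longmapsto T^{(s-2)/2d} \mu^s.
\end{align}

On the mirror side, put $\sfw \coloneqq x_1^a+\cdots+x_N^a$, $w_0 \coloneqq x_1 \cdots x_N$, and $S \coloneqq \bC[\![x_1,\ldots,x_N]\!]$. Let $G$ be the group of diagonal matrices $g=(g_1,\ldots,g_N)$ with $g_j^a=1$ and $\det g=1$. The symbol $\mf_G$ stands for the idempotent-completed dg category of $G$-equivariant matrix factorizations.

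\begin{theorem} \label{th:main}
For every $a > n+2$, there is a quasi-equivalence
\begin{align} \label{eq:main}
\cF(X) \simeq \mf_G(\bA^{n+2}, \sfw - x_1 \cdots x_{n+2})
\end{align}
of $\bC$-linear pretriangulated $A_\infty$-categories. Likewise, $\cF_\Lambda(X)$ is quasi-equivalent to the same category of matrix factorizations taken over $\Lambda$.
\end{theorem}

In Theorem~\ref{th:main}, a $\bZ/2\bZ$-graded category is viewed as a $\bZ$-graded category with $2$-periodic morphism spaces, and the equivalence need not commute with the periodicity isomorphisms. We deduce it from the following statement, which keeps track of them.

\begin{theorem} \label{th:periodic}
Let $a>n+2$ and $M \coloneqq \lfloor (n-1)/d \rfloor$. There are complex numbers $c_0 \ne 0, c_1, \ldots, c_M$ such that
\begin{align} \label{eq:W}
W \coloneqq \sfw - \sum_{m=0}^M c_m (x_1 \cdots x_{n+2})^{1+md}
\end{align}
admits quasi-equivalences
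\[
\cF(X) \simeq \mf_G(S,W), \qquad
\cF_\Lambda(X) \simeq \mf_G \big( \Lambda[\![x_1,\ldots,x_N]\!], T^{-1/d} W \big)
\]
of $\bZ/2\bZ$-graded $A_\infty$-categories. A Lagrangian with a weak bounding cochain of non-zero potential value has vanishing Floer cohomology.
\end{theorem}

Ueda \cite{Ued25} proved \eqref{eq:main} for $a>2n+1$ by means of a Lagrangian correspondence. This is exactly the range in which $M=0$, and in that range our generators carry the zero bounding cochain. Curves are treated in \cite{Sei11,Efi12}, and Calabi--Yau and Fano hypersurfaces in \cite{She15,She16}.

We do not determine the constants $c_m$. They are the analogue of the mirror map left undetermined in \cite{She15}, and the proof in \cite{Ued25} also contains an undetermined non-zero constant, which plays the role of $c_0$. We expect the $c_m$ to be governed by the generalized mirror transformation \cite{Iri08}, and we expect $c_1 \ne 0$ whenever $a \le 2n+1$. We do not prove this, and nothing below depends on it. The natural route is the compatibility of the cyclic open-closed map with connections, which is established in \cite{GS25} under a semipositivity assumption.

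Our strategy is that of Seidel, Efimov, and Sheridan \cite{Sei11,Efi12,She15}: we study deformations of an exterior algebra realized by Sheridan's spheres. The Cardy relation is used as in Ganatra \cite{Gan16} and Sanda \cite{San21}, together with a dimension count as in \cite{Ued25}. Since $X$ is not semipositive for $a<2n$, we work with virtual counts throughout. We assume neither equivariant perturbations nor an embedding of the relative Fukaya category into $\cF_\Lambda(X)$. Only the parities of two counts of polygons are imported from earlier work, and the non-vanishing of $c_0$ is deduced from the Cardy relation.

The following facts are taken from \cite{AFOOO}.
\begin{itemize}
\item[(F1)] For a compatible almost complex structure, a finite transverse collection of Lagrangians forms a cyclic, strictly unital, curved filtered $A_\infty$-category, which is independent of choices up to homotopy equivalence. The space $\hom(L,L)$ is the cohomology of $L$, and $\hom(L,L')$ is spanned by $L \cap L'$ for $L \ne L'$. The operations are built from virtual counts of stable holomorphic polygons by sums over trees. In particular, a homotopy class of polygons contributes only if it has virtual dimension zero and is glued from holomorphic pieces.
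\item[(F2)] For a finite set $\cA$ of objects of potential value zero, the open-closed map $\OC \colon \HH_*(\cA) \to H^{*+n}(X;\Lambda)$ takes the Mukai pairing to the Poincar\'e pairing, up to signs depending on degrees. This is the Cardy relation; see \cite{Gan16,San21} for this formulation.
\item[(F3)] If the image of $\OC$ contains the unit, then $\cA$ split-generates $\cF_\Lambda(X)$, and every object of non-zero potential value has vanishing Floer cohomology \cite[Theorems 1.7 and 1.8]{AFOOO}.
\end{itemize}
Signs in $A_\infty$-relations follow \cite{Sei08}.

\section{Lagrangian spheres in the Fermat hypersurface} \label{sc:spheres}

By Moser's theorem we may take $X=\{z_1^a+\cdots+z_N^a=0\}$, with its integrable complex structure. Let $D_j=\{z_j=0\}$ and $D=\bigcup_j D_j$. The map $\phi \colon X \to \bC P^n$ raising the coordinates to the $a$-th power makes $X \setminus D$ a Galois cover of the pair of pants $P$, the complement of $N$ generic hyperplanes. Write $e_j$ for the standard basis of $\bZ^N$, and put
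\[
[N]=\{1,\ldots,N\}, \qquad e_K=\sum_{j \in K} e_j, \qquad \one=e_{[N]}, \qquad \Xi=a\bZ^N+\bZ\one.
\]
The deck group is $\Gamma=\bZ^N/\Xi$, and its character group is $G$.

Sheridan \cite{She11} constructs a Lagrangian immersion $S^n \to P$ with transverse double points. Its lifts $L_\gamma$, $\gamma \in \Gamma$, are Lagrangian for the semipositive form $\omega'=\phi^*\omega_{FS}/a$. Write $\omega-\omega'=dd^c\psi$, and choose a $\Gamma$-invariant cut-off function $\chi$ which is $1$ near $D$ and $0$ near the lifts. For small $\epsilon>0$, the form $\omega'+\epsilon\, dd^c(\chi\psi)$ is K\"ahler, and we replace $\omega$ with it by Moser's theorem. Being simply connected, the $L_\gamma$ are balanced in $X$ and exact in $X \setminus D$. We orient them by pull-back from $S^n$.

We use three results of Sheridan, in which polygons are counted with classical perturbations as in \cite{Sei08}.
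\begin{itemize}
\item[(S1)] The Floer complex of the immersion has a basis $\theta^K$ indexed by $K \subset [N]$. Here $\theta^\emptyset$ is the unit, $\theta^{[N]}$ is the point class, and the other elements come from double points. The element $\theta^K$ has parity $|K|$ and weight $e_K \in H_1(P)=\bZ^N/\bZ\one$. It has degree $n|K|/N$ for the multivalued volume form with poles of order $(N-1)/N$ along the hyperplanes \cite[Sections 2 and 3]{She11}. We write $\theta_j=\theta^{\{j\}}$.
\item[(S2)] If $K_1,K_2$ are disjoint and non-empty and $K_1 \sqcup K_2 \ne [N]$, then the count of triangles in $X \setminus D$ with inputs $\theta^{K_1},\theta^{K_2}$ and output $\theta^{K_1 \sqcup K_2}$ is $\pm 1$ \cite[Section 5]{She11}.
\item[(S3)] Consider $a$-gons with all corners at $\theta_j$, which meet $D_j$ once, miss the other $D_i$, and pass through a generic point on a given side. Their count is $\pm 1$. This is the computation of the first-order deformation classes in \cite[Sections 5 and 6]{She15}, which rests on a formula for branched covers of arbitrary degree; see also \cite[Section 2]{GHHPS}.
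\end{itemize}

By (S1), $\theta^K$ lifts to a morphism from $L_\gamma$ to $L_{\gamma+e_K}$. Since $a \ge 3$, the classes $e_K \in \Gamma$ are distinct except for $e_\emptyset=e_{[N]}$. Hence the $L_\gamma$ are embedded, and two of them meet in at most one point. All arguments below survive small Hamiltonian perturbations of the individual $L_\gamma$, so we may assume that they are transverse to any given finite collection of Lagrangians.

Let $u$ be a polygon with inputs $\theta^{K_1},\ldots,\theta^{K_s}$ and output $\theta^{K_0}$, and put $\bk=(u \cdot D_j)_{j=1}^N$ and $|\bk|=\sum_j k_j$. Comparing weights gives
\begin{align} \label{eq:weight}
e_{K_1}+\cdots+e_{K_s}-e_{K_0}=a\bk-q\one
\end{align}
for an integer $q$. The pull-back of the volume form in (S1) vanishes to order $d/N$ along each $D_j$. The virtual dimension of $u$ is therefore $t-2$, where
\begin{align} \label{eq:degree}
t = s+\frac{n}{N}\Big(|K_0|-\sum_{i=1}^s |K_i|\Big)-\frac{2d}{N}|\bk|
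= s+qn-(a-2)|\bk|.
\end{align}
Every component of a stable holomorphic polygon has $\bk \in \bN^N$. For discs this is positivity of intersections, and for spheres it is the ampleness of $D_j$.

Introduce variables $r_1,\ldots,r_N$ and put $\rho=r_1 \cdots r_N$. By a \emph{term} we mean $r^\bk$, for $\bk \in \bN^N$, times a multilinear map on the morphism spaces between the $L_\gamma$ whose non-zero coefficients satisfy \eqref{eq:weight}. We say that it has \emph{type} $(\bk,q)$, \emph{length} $s$, and \emph{degree} $t$. By (F1), the $\bC$-linear operations on the $L_\gamma$ are obtained by setting $r_j=1$ in a curved $A_\infty$-structure
\[
\mu=\sum_\bk r^\bk \mu_\bk
\]
all of whose terms have degree $2$. The first expression in \eqref{eq:degree} bounds $|\bk|$ in terms of $s$ and $t$. Thus setting $r_j=1$ in an expression of fixed degree involves only finite sums, here and below.

\begin{lemma} \label{lm:terms}
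Consider a non-zero term of type $(\bk,q)$, length $s$, and degree $t$.
\begin{enumerate}
\item If $\bk=0$, then $s=t-qn$.
\item If $\bk=e_j$ and $t \le 2$, then $q \le 0$ and $s \ge a-q$. If moreover $q=0$, then $t=2$, $s=a$, and every input index $K_i$ contains $j$.
\item If $s=0$, then on each $L_\gamma$ it is a multiple of $\rho^m \theta^\emptyset$ with $t=-2md$, or of $\rho^m\theta^{[N]}$ with $t=n-2md$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:degree}. In (2), the $j$-th coordinate of \eqref{eq:weight} shows that at least $a-q$ of the $K_i$ contain $j$. Combining $s \ge a-q$ with \eqref{eq:degree} gives $t-2 \ge q(n-1)$, and the claims follow. In (3), the output is an endomorphism, so $K_0$ is $\emptyset$ or $[N]$, and \eqref{eq:weight} forces $\bk=m\one$.
\end{proof}

Discs in $X \setminus D$ with boundary on one $L_\gamma$ are constant, so $\mu_0^0=0$. By Lemma~\ref{lm:terms}(1), $\mu_0$ consists of a product $\mu_0^2$ with $q=0$ and of longer terms with $q<0$.

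\begin{lemma} \label{lm:odd}
In the situation of \textup{(S2)}, the coefficient of $\theta^{K_1 \sqcup K_2}$ in $\mu_0^2(\theta^{K_2},\theta^{K_1})$ is non-zero. The coefficient $\beta_j(\gamma)$ of the unit of $L_\gamma$ in $\mu^a_{e_j}(\theta_j,\ldots,\theta_j)$ is also non-zero.
\end{lemma}

\begin{proof}
Let $\cM$ be the space of stable holomorphic polygons as in (S2) or (S3). In the second case the point is chosen away from the other spheres. We claim that all elements of $\cM$ have smooth domains.

A component which is a sphere, a disc on one $L_\gamma$, or a strip between two of them has $\bk \in \bN\one$. The total $\bk$ is $0$ or $e_j$, so such a component lies in $X \setminus D$ and is constant by exactness. Stability then leaves only a constant strip carrying the marked point, and the choice of the point excludes this. Any other degeneration cuts the polygon along a chord joining non-adjacent sides. A triangle has no such chord. The sides of the $a$-gon lie on the spheres $L_{\gamma+le_j}$, $l \in \bZ/a\bZ$, and non-adjacent ones are disjoint by (S1). This proves the claim.

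Thus $\cM$ is the compact zero set of a Fredholm section of index zero, and its points have no automorphisms. Such a section has a degree modulo two, which is invariant under deformations keeping the zero set compact. The argument above applies also to the classical perturbations of the equation, so this degree is odd by (S2) and (S3). The Kuranishi charts of $\cM$ are finite-dimensional reductions of the same section. Hence the virtual count is the signed count of zeros of a transverse perturbation, and is odd.

It remains to see that trees with an interior edge do not contribute to the two coefficients. The homotopy attached to such an edge vanishes unless the same $L_\gamma$ lies on both sides of it. In that case the edge cuts off a disc on $L_\gamma$, of the kind excluded above.
\end{proof}

Let $E$ be the exterior algebra on odd generators $\theta_1,\ldots,\theta_N$. Let $\cE$ be the category whose objects are the elements of $\Gamma$, in which $\hom(\gamma,\gamma')$ is spanned by the monomials $\theta^K \in E$ with $e_K=\gamma'-\gamma$. The group $\Gamma$ acts on $\cE$ by translations.

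\begin{lemma} \label{lm:algebra}
After rescaling the basis, $\mu_0^2$ is the composition of $\cE$, one has $\beta_j(\gamma)=1$ for all $j$ and $\gamma$, and the curvature $\mu^0$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
By \eqref{eq:weight}, the product of $\theta^{K_1}$ and $\theta^{K_2}$ vanishes unless $K_1$ and $K_2$ are disjoint. In the disjoint case it is a non-zero multiple of $\theta^{K_1 \sqcup K_2}$, by Lemma~\ref{lm:odd}, unitality, and the non-degeneracy of the cyclic pairing. For $i \ne j$, define $\lambda_{ij}(\gamma) \in \bC^\times$ by the relation $\theta_j\theta_i=-\lambda_{ij}(\gamma)\theta_i\theta_j$ between morphisms with source $L_\gamma$. Triple products are non-zero and associative, so $\lambda$ is a cellular $2$-cocycle on the torus $\bR^N/\Xi$ tiled by unit cubes. Rescaling the lifts of the $\theta_i$ changes $\lambda$ by an arbitrary coboundary. The class of $\lambda$ is an alternating bicharacter of $\Xi$.

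Consider the coefficient of $r_j$ in the $A_\infty$-relation with $a+1$ inputs. By Lemma~\ref{lm:terms}, it involves only $\mu_0^2$ and $\mu_{e_j}^a$. If all inputs are $\theta_j$, it reads $\beta_j(\gamma+e_j)=\beta_j(\gamma)$. Now take $a$ copies of $\theta_j$ and one $\theta_i$, starting from $L_\gamma$. For $0 \le l<a$, put $\lambda_l=\lambda_{ij}(\gamma+le_j)$, and let $A_l$ be the value of $\mu^a_{e_j}$ on the sequence whose $(l+1)$-st entry is $\mu_0^2(\theta_i,\theta_j)$ and whose other entries are $\theta_j$. The $a+1$ positions of $\theta_i$ give the relations
\[
\beta_j(\gamma+e_i)\theta_i=-\lambda_0A_0, \qquad
A_{l-1}=\lambda_lA_l \quad (0<l<a), \qquad
A_{a-1}=-\beta_j(\gamma)\theta_i.
\]
Hence
\begin{align} \label{eq:beta}
\beta_j(\gamma+e_i)=\beta_j(\gamma)\prod_{l=0}^{a-1}\lambda_{ij}(\gamma+le_j).
\end{align}
Multiplying along closed edge paths and using $\beta_j \ne 0$, we see that $ae_j$ lies in the kernel of the bicharacter. The bicharacter thus descends to the cyclic group $\Xi/a\bZ^N$, so it is trivial. We may therefore arrange $\lambda=1$ and redefine $\theta^K$ as an ordered product. Then $\beta_j$ is constant by \eqref{eq:beta}, and rescaling $\theta_j$ makes it $1$.

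By Lemma~\ref{lm:terms}(3), the curvature vanishes unless $n=2md+2$ for some $m$, and it is then of the form $\kappa_\gamma\rho^m\theta^{[N]}$. In this case $H^*(S^n)$ has no odd part. So the leading coefficient of the curvature is preserved by the homotopy equivalences relating different choices (see (F1) and \cite[Corollary 12.1]{Fuk10}). Since the oriented spheres are related by symplectomorphisms, $\int_{L_\gamma}\mu^0$ is independent of $\gamma$. The graded symmetry of the cyclic pairing, applied to $\theta_i$ and $\theta^{[N] \setminus \{i\}}$, shows that $\int_{L_\gamma}\theta^{[N]}$ is independent of $\gamma$ as well. Hence so is $\kappa_\gamma$.
\end{proof}

\section{Deformations of exterior algebras}

Let $\fg^t$ be the product over all types of the spaces of normalized Hochschild cochains of $\cE$ which are terms of degree $t$. The Gerstenhaber bracket adds types and has degree $-1$. Write $\fm$ for the composition of $\cE$, and put $\delta=[\fm,-]$.

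Call $a|\bk|-q$ the \emph{level} of a term, and let $\fg_+$ be the pronilpotent subalgebra of terms of positive level. By \eqref{eq:degree} and $s \ge 0$, it contains every term of degree at most $2$ with $\bk \ne 0$ or $q<0$. So $\mu-\fm$ is a Maurer--Cartan element of $\fg_+$. A \emph{gauge transformation} is a map $\mu \mapsto e^{\ad \eta}\mu$ with $\eta \in \fg_+^1$. Lemma~\ref{lm:terms} has three consequences.
\begin{itemize}
\item Gauge transformations do not change the terms of type $(e_j,0)$, since every term of $\eta$ with $|\bk| \le 1$ has $q<0$.
\item They do not change $\mu^0$. Indeed, $\mu^0$ can be non-zero only for even $n$. In that case $\eta$ has no term of length zero, and all terms of length zero and degree $2$ have the same level.
\item If $\mu$ is gauge equivalent to an uncurved structure $\mu'$, then the length-zero part of the corresponding $A_\infty$-isomorphism gives bounding cochains $b_\gamma$ of the form \eqref{eq:b}. The objects $(L_\gamma,b_\gamma)$ form a category isomorphic to $(\cE,\mu')$ at $r_j=1$. One has $b_\gamma=0$ unless $2d$ divides $n-1$.
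\end{itemize}

The action of $\Gamma$ splits $\fg$ into eigenspaces $\fg_g$ indexed by $g \in G$. The complex $(\fg_g,\delta)$ consists of the terms in the Hochschild complex of $E$ with coefficients in the bimodule $E$ twisted by $g$. For one generator $\theta$, the cohomology of that complex is $\bC[x] \otimes \bigwedge(\theta)$ if the twist is trivial. Otherwise it is spanned by the length-zero cochain $\theta$, since the differential takes $x^p$ to a non-zero multiple of $x^{p+1}\theta$. Put $J=\{j \mid g_j \ne 1\}$, and let $\xi_g$ be the length-zero cochain $\theta^J$. By the K\"unneth formula, $H(\fg_g,\delta)$ has the topological basis
\begin{align} \label{eq:basis}
r^\bk x^\bp \theta^K \xi_g, \qquad \bp-e_{K \sqcup J}=a\bk-q\one,
\end{align}
where $\bp \in \bN^N$ and $K$ are supported outside $J$. This class has length $|\bp|$ and degree $|K|+|J|+2(|\bk|-q)$. We put $w_j=r_jx_j^a$ for $1 \le j \le N$.

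\begin{proposition} \label{pr:invariant}
The structure $\mu$ is gauge equivalent to a $\Gamma$-invariant one.
\end{proposition}

\begin{proof}
Let $g \ne 1$. The coordinates of \eqref{eq:basis} indexed by $J$ show that $k_j$ takes a single value $m$ on $J$, and that $q=am+1$. The other coordinates show that the basis consists of the elements
\begin{align} \label{eq:twisted}
\rho^m \xi_g \prod_{i \notin J} \zeta_i, \qquad
\zeta_i \in \{\, w_i^\nu\theta_i,\ w_i^{\nu+1}/x_i \mid \nu \ge 0 \,\}.
\end{align}
In particular, every class satisfies
\begin{align} \label{eq:q}
q=a\min_j k_j+1>0.
\end{align}

Call $|\bk|$ the \emph{order}, and write $\mu_{(l)}$ for the part of $\mu$ of order $l$. All terms of $\mu_{(0)}$ and $\mu_{(1)}$ have $q \le 0$. Among their non-invariant components, those of lowest level are $\delta$-closed. They are then $\delta$-exact by \eqref{eq:q}, and can be removed by a gauge transformation. Iterating this, we may assume that $\mu_{(0)}$ and $\mu_{(1)}$ are invariant.

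The operator $[\mu_{(0)}-\fm,-]$ preserves $\bk$ and lowers $q$. By \eqref{eq:q}, the spectral sequence of the filtration by $q$ degenerates. So $H_g \coloneqq H(\fg_g,[\mu_{(0)},-])$ also has the basis \eqref{eq:twisted}. Let $d_1$ be the operator on $H_g$ induced by $[\mu_{(1)},-]$. As the right hand side of \eqref{eq:q} is non-decreasing in $\bk$, only the part of $\mu_{(1)}$ with $q=0$ contributes to $d_1$. The class of that part is $\sum_j w_j$ by Lemma~\ref{lm:algebra}.

We compute $d_1$ in the Gerstenhaber algebra $\HH^*(E \rtimes \langle g \rangle)$. The bracket with $x_j^a$ is a derivation, and it is the Schouten bracket on polynomials in $x_i$ and $\theta_i$ for $i \notin J$. It kills $\xi_g$, because $[x_j^a,\xi_g]$ has length $a-1$, whereas a class $x^\bp\theta^K\xi_g$ of the same weight has $|\bp|=a+|K|$. So $d_1$ acts on each factor of \eqref{eq:twisted} by
\[
w_i^\nu\theta_i \longmapsto \pm a\,w_i^{\nu+1}/x_i.
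\]
Hence $(H_g,d_1)$ is acyclic unless $J=[N]$. If $J=[N]$, then $H_g$ is spanned by classes of length zero.

Suppose now that $\mu$ is invariant in orders less than $l$, where $l \ge 2$, and let $\mu'$ be its non-invariant part. The equation $[\mu,\mu]=0$ gives
\[
[\mu_{(0)},\mu'_{(l)}]=0, \qquad [\mu_{(0)},\mu'_{(l+1)}]+[\mu_{(1)},\mu'_{(l)}]=0.
\]
So $\mu'_{(l)}$ defines a $d_1$-cocycle in each $H_g$. This cocycle is exact if $J \ne [N]$. It is zero if $J=[N]$, because the curvature is invariant. We can therefore write
\[
\mu'_{(l)}=[\mu_{(0)},\eta_{(l)}]+[\mu_{(1)},\eta_{(l-1)}], \qquad [\mu_{(0)},\eta_{(l-1)}]=0,
\]
for some $\eta=\eta_{(l-1)}+\eta_{(l)} \in \fg_+^1$. The bracket $[\eta,\mu]$ begins with $-\mu'_{(l)}$, and $[\eta,[\eta,\mu]]$ has order at least $2l-1>l$. Hence $e^{\ad\eta}\mu$ is invariant up to order $l$. The composite of these transformations converges.
\end{proof}

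The next lemma describes the potentials that will occur. It also holds in $S$, with the same proof, after setting $r_j=1$.

\begin{lemma} \label{lm:Jacobian}
For a sequence $(c_m)_{m \ge 0}$ of complex numbers, put
\begin{align} \label{eq:normal form}
W=\sum_{j=1}^N w_j-\sum_{m \ge 0}c_m\rho^mw_0^{1+md}, \qquad z=\rho w_0^d, \qquad h=\sum_{m \ge 0}(1+md)c_mz^m.
\end{align}
Let $I \subset \bC[\![r,x]\!]$ be the ideal generated by the $\partial W/\partial x_j$. Then $aw_j-hw_0 \in I$ and $w_j^N \in I$ for $1 \le j \le N$. If $c_0 \ne 0$, then $w_0^{n+1} \in I$.
\end{lemma}

\begin{proof}
One has $\partial W/\partial x_j=ar_jx_j^{a-1}-hw_0/x_j$, which gives the first claim. Modulo $I$,
\[
h^Nw_0^{N-1} \equiv a^{N-1}h\,w_2 \cdots w_N
= a^{N-1}r_2 \cdots r_N\Big(\frac{w_0}{x_1}\Big)^{a-1}\frac{hw_0}{x_1}
\equiv a^N\rho w_0^{a-1}=a^Nzw_0^{N-1}.
\]
The power series $h^N-a^Nz$ is a unit if $c_0 \ne 0$, and is $z$ times a unit if $c_0=0$. This gives the last claim. In both cases it shows that $w_1 \cdots w_N=zw_0^N$ lies in $I$. Since the $w_j$ are congruent to each other, $w_j^N \in I$.
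\end{proof}

We use Kontsevich's formality theorem \cite{Kon03} in the way of \cite{Sei11,Efi12}. It provides an $L_\infty$-quasi-isomorphism $U=(U_l)_{l \ge 1}$ from the Lie algebra $\bC[x] \otimes E$ of polyvector fields to the normalized Hochschild complex of $E$. This morphism is equivariant for the torus rescaling the $\theta_j$, and it respects the $\bZ$-grading in which each $\theta_j$ has degree one. Its first term is right inverse to the map
\[
\varphi \mapsto \varphi(v,\ldots,v), \qquad v=\sum_j x_j\theta_j.
\]
It therefore preserves types. Consequently, $U_*$ is a bijection between gauge classes of Maurer--Cartan elements of positive level in polyvector fields and in the invariant part of $\fg$.

\begin{proposition} \label{pr:normal form}
The structure $\mu$ is gauge equivalent to $\fm+U_*(W)$ for some $W$ of the form \eqref{eq:normal form}. If $c_0 \ne 0$, one can take $c_m=0$ for $m>M$.
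\end{proposition}

\begin{proof}
By Proposition~\ref{pr:invariant}, $\mu$ is gauge equivalent to $\fm+U_*(\pi)$, where $[\pi,\pi]=0$ and $\pi=\pi_0+\pi_2+\pi_4+\cdots$ is a sum of $2l$-vector fields $\pi_{2l}$. The functions in \eqref{eq:basis} for $g=1$ are the monomials
\[
\rho^mw_0^{\nu_0}w_1^{\nu_1} \cdots w_N^{\nu_N}, \qquad \min_{j \ge 1}\nu_j=0,
\]
and such a monomial has degree $2(\nu_0+\cdots+\nu_N-md)$. The terms of type $(e_j,0)$ have not changed, so
\[
\pi_0=W_0+\sum_{m \ge 1}\rho^mQ_m(w_0,\ldots,w_N), \qquad W_0=\sum_{j=1}^N w_j-c_0w_0,
\]
where $Q_m$ is a homogeneous polynomial of degree $1+md$.

Let $I_0$ be the Jacobian ideal of $W_0$, and let $m \ge 1$. The flows of degree one vector fields divisible by $\rho^m$ allow us to add to $\pi_0$ any degree two element of $\rho^mI_0$, modulo $\rho^{m+1}$. By Lemma~\ref{lm:Jacobian}, $Q_m$ is congruent modulo $I_0$ to a multiple of $w_0^{1+md}$. It is congruent to zero if $c_0 \ne 0$ and $1+md>n$. By induction on $m$, we may assume that $\pi_0=W$ has the required form.

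By Lemma~\ref{lm:Jacobian}, the zero locus of $I$ lies in $\{r_1x_1=\cdots=r_Nx_N=0\}$, which has codimension $N$. So the $\partial W/\partial x_j$ form a regular sequence. Hence the Koszul complex $(\bC[\![r,x]\!] \otimes E,[W,-])$ is exact in positive exterior degrees, and so is each of its homogeneous components.

Let $l \ge 1$ be minimal with $\pi_{2l} \ne 0$. Then $[W,\pi_{2l}]=0$, so $\pi_{2l}=[W,\eta]$ for a $(2l+1)$-vector field $\eta$ of degree one. It has positive level, since by Lemma~\ref{lm:terms}(1) the only polyvector fields of degree one with $\bk=0$ and $q \ge 0$ are vector fields. The transformation $e^{\ad\eta}$ removes $\pi_{2l}$ and fixes the components of lower exterior degree. After finitely many steps, $\pi=W$.
\end{proof}

\section{Matrix factorizations and split-generation}

From now on we set $r_j=1$, and regard $W$ as an element of $S$. It has an isolated critical point by Lemma~\ref{lm:Jacobian}. Let $\cA \subset \cF(X)$ be the full subcategory of the objects $(L_\gamma,b_\gamma)$ obtained from Proposition~\ref{pr:normal form}. Let $\cA_\Lambda \subset \cF_\Lambda(X)$ be its $\Lambda$-linear counterpart.

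\begin{proposition} \label{pr:mf}
The idempotent-complete pretriangulated hulls of $\cA$ and $\cA_\Lambda$ are quasi-equivalent to $\mf_G(S,W)$ and $\mf_G(\Lambda[\![x]\!],T^{-1/d}W)$ respectively, as $\bZ/2\bZ$-graded categories.
\end{proposition}

\begin{proof}
We use the localized mirror functor of Cho, Hong, and Lau \cite{CHL17}. View $\mu=\fm+U_*(W)$ as a strictly unital $G$-equivariant $A_\infty$-structure on $E$. The cochain $U_l(W,\ldots,W)$ takes $s$ inputs of total exterior degree $e$ to exterior degree $e-s+2-2l$, and it vanishes for $s<N$. Hence only $l=1$ contributes to
\begin{align} \label{eq:disc potential}
\sum_s\mu^s(v,\ldots,v)=W \cdot 1.
\end{align}
Put $\cK=S \otimes E$, and define
\[
\partial y=\sum\mu(y,v,\ldots,v), \qquad
F^k(\alpha_k,\ldots,\alpha_1)(y)=\sum\mu(\alpha_k,\ldots,\alpha_1,y,v,\ldots,v).
\]
By \eqref{eq:disc potential}, unitality, and the $A_\infty$-relations, these formulas define a matrix factorization $(\cK,\partial)$ of $W$ and a $G$-equivariant $A_\infty$-morphism $F \colon E \to \End_S(\cK)$, once the usual signs are inserted. (A sign convention that replaces $W$ with $-W$ does not affect the shape of $W$, after rescaling the $x_j$.)

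Write $\partial=\sum_{l \ge 0}\partial_l$, where $\partial_l$ changes the exterior degree by $1-2l$. Then $\partial_0$ is multiplication by $v$, so $(\cK,\partial_0)$ is the Koszul resolution of the residue field. The other $\partial_l$ form a system of higher homotopies for $W$. By \cite[Section 7]{Eis80}, $\cK$ is the stabilized residue field up to a shift. So the cohomology of $\End_S(\cK)$ has dimension $2^N$ \cite{Dyc11}.

Modulo the maximal ideal of $S$, the operator $F^1(\alpha)$ is multiplication by $\alpha$ up to sign, whereas all coboundaries vanish. Thus $F^1$ is injective on cohomology, and hence a quasi-isomorphism. Taking isotypic components identifies $\cA$ with the full subcategory of the twists of $\cK$ by the characters of $G$. These split-generate $\mf_G(S,W)$ \cite[Section 2.5]{PV12}.

Over $\Lambda$, the substitution \eqref{eq:rescale} turns the right hand side of \eqref{eq:disc potential} into $T^{-1/d}W(T^{1/2d}x)$. The same argument applies, followed by a rescaling of the coordinates.
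\end{proof}

\begin{lemma} \label{lm:dimension}
One has $\dim \HH_*(\cA_\Lambda)=\dim H^*(X)$ if $c_0 \ne 0$, and $\dim \HH_*(\cA_\Lambda)>\dim H^*(X)$ if $c_0=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:mf} and \cite[Theorem 2.5.4]{PV12}, the dimension of $\HH_*(\cA_\Lambda)$ is that of
\[
\bigoplus_{g \in G}\Big(\Jac(W|_{\operatorname{Fix}(g)}) \cdot \bigwedge_{i \notin J}dx_i\Big)^G,
\]
where $J=\{j \mid g_j \ne 1\}$ as before.

For $g \ne 1$, the restriction of $W$ is $\sum_{i \notin J}x_i^a$. The weight of a monomial form in this summand has coordinates $0$ on $J$, and coordinates between $1$ and $a-1$ outside $J$. It lies in $\Xi$ only if $J=[N]$, in which case the summand is one-dimensional. The elements with $J=[N]$ correspond to the sequences in $\{1,\ldots,a-1\}^N$ whose sum is divisible by $a$. As noted in \cite{Ued25}, Griffiths' description of the primitive cohomology of the Fermat hypersurface shows that their number is $\dim H^*(X)-(n+1)$. It remains to compare $\dim\Jac(W)^G$ with $n+1$.

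Suppose $c_0=0$. Then $W-\sfw$ vanishes to order at least $N(1+d)>a$, so the associated graded ring of $\Jac(W)$ is $\Jac(\sfw)$. The invariant part of the latter has the basis $1,w_0,\ldots,w_0^{a-2}$, and $a-1>n+1$ by \eqref{eq:general type}.

Suppose $c_0 \ne 0$. The ring $S^G$ is topologically generated by $w_0,\ldots,w_N$. So Lemma~\ref{lm:Jacobian} shows that $\Jac(W)^G$ is spanned by the powers of $w_0$, and that $w_0^{n+1}=0$. We must check that $w_0^n \ne 0$.

Each $x_ix_j\,\partial^2W/\partial x_i\partial x_j$ is a linear combination of $w_j$ and positive powers of $w_0$. Hence each monomial of $w_0^2\Hess(W)$ can be written as $w_0^{\nu_0} \cdots w_N^{\nu_N}$ with $\nu_0+\cdots+\nu_N \ge N$. Since $w_1 \cdots w_N=w_0^a$ and $a>N$, we may assume that $\nu_j=0$ for some $j \ge 1$. Divisibility by $x_j^2$ then forces $\nu_0 \ge 2$. So $\Hess(W)$ is a linear combination of products of at least $n$ of the $w_j$, $0 \le j \le N$, and it is a multiple of $w_0^n$ in $\Jac(W)$. The Hessian of an isolated singularity is non-zero in the Jacobian ring, so $w_0^n \ne 0$.
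\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:periodic}]
By Proposition~\ref{pr:mf} and \cite[Section 2.5]{PV12}, $\cA_\Lambda$ is smooth and proper. Its Mukai pairing is therefore non-degenerate \cite{Shk13}, and (F2) implies that $\OC$ is injective on $\HH_*(\cA_\Lambda)$. Lemma~\ref{lm:dimension} now shows that $c_0 \ne 0$ and that $\OC$ is bijective. By Proposition~\ref{pr:normal form}, $W$ can be taken of the form \eqref{eq:W}. The assertions over $\Lambda$ follow from (F3) and Proposition~\ref{pr:mf}.

Let $Y$ be a balanced Lagrangian with a bounding cochain of the form \eqref{eq:b}. It is split-generated by $\cA$ if and only if its unit lies in the image of the composition map
\[
H\big(\hom(\cA,Y) \otimes_\cA \hom(Y,\cA)\big) \to H(\hom(Y,Y)),
\]
where the tensor product is the bar complex (cf.~\cite{Abo10}). This condition is unaffected by extending scalars from $\bC$ to $\Lambda$. It is also unaffected by \eqref{eq:rescale}, which is undone by rescaling the summands of the bar complex according to their length. Since the condition holds over $\Lambda$, the category $\cA$ split-generates $\cF(X)$. Proposition~\ref{pr:mf} completes the proof.
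\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The equation
\[
y=\sum_{m=0}^Mc_m(y^Nw_0^d)^m
\]
has a unique solution $y \in \bC[\![w_0]\!]$, found by iteration, and $y(0)=c_0 \ne 0$. Choose $\sigma \in \bC[\![w_0]\!]$ with $\sigma^d=y$. The substitution $x_j \mapsto \sigma x_j$ is a $G$-equivariant automorphism of $S$, and
\[
W(\sigma x)=\sigma^a\sfw-\sigma^Nw_0\sum_{m=0}^Mc_m(y^Nw_0^d)^m=\sigma^a(\sfw-w_0).
\]
Choose a square root $\varepsilon \in \bC[\![w_0]\!]$ of the unit $\sigma^a$. Send a matrix factorization $(\cK,\partial)$ to $(\cK,\varepsilon\partial)$, and multiply morphisms of degree $k \in \bZ$ by $\varepsilon^k$. This defines an isomorphism
\[
\mf_G(S,\sfw-w_0) \cong \mf_G(S,\sigma^a(\sfw-w_0))
\]
of $\bZ$-graded dg categories. With Theorem~\ref{th:periodic}, it gives $\cF(X) \simeq \mf_G(S,\sfw-w_0)$.

At a critical point of $\sfw-w_0$ on $\bA^N$, one has $ax_j^a=w_0$ for all $j$, and the critical value is $-dw_0/a$. So the origin is the only singular point of the zero fiber. Passing to the completion at the origin therefore does not change the idempotent-completed category \cite{Orl11,Dyc11}, and \eqref{eq:main} follows. Over $\Lambda$, one argues in the same way with the unit $T^{-1/d}\sigma^a$.
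\end{proof}

\end{document}
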